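\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ft}[1]{\widehat{\mathbf 1}_{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bw}{\mathbf w}
\newcommand{\bu}{\mathbf u}

\begin{document}

\title[Nearly minimal Fourier norms]
{Subsets of the integers and of the line\\ with nearly minimal Fourier norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

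\begin{abstract}
The exponential sum over any set of $N$ integers has $L^1$ norm at least
$4\pi^{-2}\log N-O(1)$. This is Littlewood's conjecture with its optimal constant.
A set that comes close to the bound differs little from an arithmetic progression.
For $p>1$ close to $1$, intervals are the only subsets of $\R$ of given measure
whose Fourier transforms have least $L^p$ norm.
\end{abstract}

\maketitle

\section{Introduction}

Write $e(\xi)=e^{2\pi i\xi}$ and $\T=\R/\Z$. For a finite set $A\subset\Z$, and for a
measurable set $E\subset\R$ of finite measure, let
\[
\ft A(\xi)=\sum_{n\in A}e(n\xi)\quad(\xi\in\T),\qquad
\ft E(\xi)=\int_E e(x\xi)\,dx\quad(\xi\in\R).
\]
Here $|A|$ will be the cardinality of $A$ and $|E|$ the measure of $E$, and $E^\star$ is
the interval centered at $0$ of length $|E|$. A \emph{progression} is a finite
arithmetic progression in $\Z$, possibly empty. We measure departure from the model
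sets by
\[
\delta(A)=\min_P|A\sd P|,\qquad \delta(E)=\inf_I|E\sd I|,
\]
where $P$ ranges over all progressions and $I$ over all intervals of length $|E|$.

The $L^2$ norms of these transforms depend only on the size of the set. The $L^4$ norm
is the Gowers norm of order $2$. Christ \cite{ChristGowers} showed that among subsets of
$\R$ of given measure only intervals maximize it, and that near maximizers are close to
intervals. Progressions and intervals are maximizers for all even exponents, because
the norm then counts solutions of a linear equation and rearrangement inequalities
apply \cite{Gabriel,HL}. One expects them to be extremal for other exponents too, as
maximizers when $p>2$ and as minimizers when $p<2$. The first range is investigated in
\cite{ChristFourier}. This paper concerns the far end of the second, where there is
nothing to count.

The question for $p=1$ goes back to Hardy and Littlewood \cite{HL}. A progression $P$
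with $N$ terms satisfies $\norm{\ft P}_1=4\pi^{-2}\log N+O(1)$, and the strong form of
Littlewood's conjecture asserts that no set of $N$ integers gives a smaller value. We
prove this up to a bounded additive error, with an extra term that controls the set.

\begin{theorem}\label{thm:Z}
There are absolute constants $c,C>0$ such that every set $A$ of $N\ge1$ integers satisfies
\[
\int_{\T}|\ft A|\ \ge\ \frac4{\pi^2}\log N+c\log\big(1+\delta(A)\big)-C.
\]
\end{theorem}

The least $L^1$ norm of an exponential sum over $N$ integers is therefore
$4\pi^{-2}\log N+O(1)$. If $\norm{\ft A}_1\le 4\pi^{-2}\log N+K$ with $K\ge1$, then $A$
differs from a progression in at most $e^{O(K)}$ elements. The logarithmic dependence on
$\delta(A)$ is optimal, as one sees by applying the triangle inequality to a union of
two intervals.

The bound $\norm{\ft A}_1\ge c_0\log N$, for some $c_0>0$, was proved by Konyagin
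\cite{Konyagin} and by McGehee, Pigno and Smith \cite{MPS}. Stegeman \cite{Stegeman}
and Yabuta \cite{Yabuta} obtained $c_0\approx0.13$. The best earlier constant known to
us is about $0.17$, due to Bloom and Green \cite{BloomGreen}, whereas
$4\pi^{-2}=0.405\ldots$. Partial structural information about sets with
$\norm{\ft A}_1\le K\log N$, for arbitrary $K$, is obtained in \cite{Bedert,BloomGreen}.
See \cite{BurginMao} for subsets of $\Z^d$.

On the line the additive error can be removed. The result is an exact rearrangement
inequality, together with its cases of equality and of near equality.

\begin{theorem}\label{thm:R}
There exist $p_0\in(1,2)$ and $c>0$ such that for every $p\in(1,p_0]$ and every
measurable $E\subset\R$ with $0<|E|<\infty$,
\[
\norm{\ft E}_p^p\ \ge\ \norm{\ft{E^\star}}_p^p+\frac{c}{p-1}\,\delta(E)^{p-1}.
\]
In particular $\norm{\ft E}_p\ge\norm{\ft{E^\star}}_p$, with equality if and only if $E$
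is an interval up to a null set.
\end{theorem}

The remainder is of the correct order for all unions of two intervals.

In \S\ref{sec:prelim} the norms are written as superpositions of logarithmic integrals
$\mu(t)$, one for each scale $t$. In \S\ref{sec:prediction} we read $\mu(t)$ as the cost
of predicting $\one_A$ from its past, and show that the left end of $A$ accounts for a
cost of about $1/t$. A long progression costs about $4/(\pi t)$. The central step, in
\S\ref{sec:periods}, shows that a set without many almost periods incurs a second,
orthogonal cost of about $1/(2t)$. Since $4/\pi<3/2$, every serious competitor has many
almost periods, and \S\ref{sec:progressions} deduces that it is essentially a union of
a few progressions. Such unions are analyzed in \S\ref{sec:digression}. The two theorems
are proved in \S\ref{sec:proofZ} and \S\ref{sec:proofR}.

Several ideas are borrowed. Functions with one-sided spectrum are used to exploit the
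order of $A$ in \cite{MPS}. The additive energy of initial segments of $A$ is brought
into the problem in \cite{Bedert,BloomGreen}. The splitting of a set into parts that do
not interact is modeled on \cite{GreenSisask}, and the counting in
\S\ref{sec:progressions} is close to arguments in \cite{KonyaginLev,Lev}.

We do not prove the strong conjecture in its exact form. Theorem~\ref{thm:Z} reduces it
to sets that differ from a progression in a bounded number of elements. Nor do we reach
exponents near $2$. One lemma is proved by compactness, so no numerical values of $c$
and $p_0$ are obtained.

\section{Preliminaries}\label{sec:prelim}

Functions on $\Z$ are real-valued, $\N=\{1,2,\dots\}$, and $\tilde g(n)=g(-n)$. An
unmarked norm is an $\ell^2$ norm, and $\norm{\xi}_\T$ is the distance from $\xi$ to
$\Z$. Implied constants are absolute unless a subscript or the text says otherwise.

\begin{definition}
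For $t>0$ let
\[
\mu_A(t)=\int_\T\log\big(1+t^{-2}|\ft A|^2\big),\qquad
\mu_E(t)=\int_\R\log\big(1+t^{-2}|\ft E|^2\big).
\]
\end{definition}

For $0<p<2$ and $y\ge0$ one has
\begin{equation}\label{eq:scalar}
\int_0^\infty t^{p-1}\log(1+y^2/t^2)\,dt=\kappa_p\,y^p,\qquad
\kappa_p=\frac{\pi}{p\sin(\pi p/2)}.
\end{equation}
Hence
\begin{equation}\label{eq:superposition}
\pi\norm{\ft A}_1=\int_0^\infty\mu_A(t)\,dt,\qquad
\kappa_p\norm{\ft E}_p^p=\int_0^\infty t^{p-1}\mu_E(t)\,dt.
\end{equation}

The function $y\mapsto\sqrt{\log(1+y^2)}$ is $1$-Lipschitz on $[0,\infty)$, because
$\log(1+y^2)\ge y^2/(1+y^2)$. By Plancherel's theorem,
\begin{equation}\label{eq:lipschitz}
\big|\mu_A(t)^{1/2}-\mu_{A'}(t)^{1/2}\big|\le t^{-1}|A\sd A'|^{1/2}.
\end{equation}
Consequently
\begin{equation}\label{eq:perturb}
\mu_A(t)\ge\mu_{A'}(t)-2t^{-1}\mu_{A'}(t)^{1/2}|A\sd A'|^{1/2}.
\end{equation}
Both inequalities hold equally for subsets of $\R$.

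\begin{lemma}\label{lem:annuli}
Let $A'$ be a union of at most $n$ progressions, all of common difference $d$. Suppose
that $2\le t\le b$ and $|A\sd A'|\le nt$. Then
\[
\int_t^b\mu_A(s)\,ds\ \ge\ \pi\int_{1/b\le\norm{d\xi}_\T\le1/t}|\ft{A'}|\ -\ O_n(1).
\]
\end{lemma}

\begin{proof}
The progressions may be taken to be disjoint, so
$|\ft{A'}(\xi)|\le n/(2\norm{d\xi}_\T)$. By \eqref{eq:scalar} this gives
$\mu_{A'}(s)\le\pi n/s$. Thus \eqref{eq:perturb} shows that
$\mu_A(s)\ge\mu_{A'}(s)-O_n(t^{1/2}s^{-3/2})$, and it suffices to treat $A=A'$. For
$y\ge0$,
\[
\int_t^b\log(1+y^2/s^2)\,ds\ \ge\ \pi y-t\log(1+y^2/t^2)-2t-y^2/b .
\]
Put $y=|\ft{A'}(\xi)|$ and integrate over the indicated set, whose measure is at most
$2/t$. Each of the last three terms contributes $O_n(1)$.
\end{proof}

Two results from additive combinatorics will be needed. The first is a form of the
Balog--Szemer\'edi--Gowers theorem due to Reiher and Schoen \cite{ReiherSchoen}.

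\begin{lemma}\label{lem:BSG}
If $B\subset\Z$ is finite and $\norm{\one_B*\tilde\one_B}^2\ge|B|^3/K$, then some
$X\subset B$ satisfies $|X|\ge\frac12K^{-1/2}|B|$ and $|X-X|=O(K^4|X|)$.
\end{lemma}

The second is a case of the $L^2$ almost periodicity theorem of Croot and Sisask
\cite{CrootSisask}.

\begin{lemma}\label{lem:CS}
Let $X,S\subset\Z$ be finite, with $|S-X|\le L|X|$, and let $0<\eta<1$. There is
$T\subset S$ with $|T|\ge(2L)^{-9/\eta^2}|S|$ such that $\varphi=\one_X*\tilde\one_X$
satisfies $\norm{\varphi-\varphi(\cdot-d)}^2\le\eta^2|X|^3$ for every $d\in T-T$.
\end{lemma}

\section{Linear prediction}\label{sec:prediction}

The next lemma is the classical Szeg\H o--Kolmogorov formula \cite{GS} in our setting.

\begin{lemma}\label{lem:szego}
Let $f=\one_A$ and $t>0$. There exist $h,\rho\in\ell^1(\Z)$, with $h$ supported in $\N$,
such that
\begin{equation}\label{eq:predict}
f=h*f+\rho,\qquad t\norm h^2+t^{-1}\norm\rho^2=t\big(e^{\mu_A(t)}-1\big).
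\end{equation}
\end{lemma}

\begin{proof}
By the Fej\'er--Riesz theorem, $1+t^{-2}|\ft A(\xi)|^2=|q(e(\xi))|^2$ for a polynomial $q$
without zeros in the closed unit disk. Its coefficients can be taken real, since the
left side is even. Jensen's formula gives $q(0)^2=e^{\mu_A(t)}$. Define $h$ by
$q(0)/q(z)=1-\sum_{k\ge1}h(k)z^k$, and let $\rho=f-h*f$. Then
$|1-\hat h|^2+t^{-2}|\hat\rho|^2=e^{\mu_A(t)}$ on $\T$. Integrate this identity.
\end{proof}

We regard $\bw=(t^{1/2}h,\,t^{-1/2}\rho)$ as a vector in $\ell^2\oplus\ell^2$. Lower
bounds for $\norm\bw$ come from pairing the equation $f=h*f+\rho$ with functions
concentrated near the left end of a set.

\begin{definition}\label{def:test}
Let $g:\Z\to\{0,\pm1\}$ have support $b_0<b_1<\dots<b_{m-1}$. Let $s\ge1$ and
$\theta=e^{-1/s}$. The \emph{test pair} of $g$ at scale $s$ is
\[
x=\sum_j\theta^jg(b_j)\one_{\{b_j\}},\qquad y=\one_\N\cdot(x*\tilde g).
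\]
Thus $y=\sum_j\theta^jg(b_j)v_j$, where $v_j(k)=\one_\N(k)\,g(b_j-k)$.
\end{definition}

\begin{lemma}\label{lem:test}
If $h$ is supported in $\N$, then $\ip{h*g}{x}=\ip hy$. Moreover,
\[
\ip gx\ge s(1-e^{-m/s}),\quad \norm x_1\le s+1,\quad
\norm x^2\le\tfrac12s+1,\quad \norm y^2\le\tfrac12s^3.
\]
\end{lemma}

\begin{proof}
The identity is immediate, and the first three bounds concern geometric series. The
function $v_j$ has exactly $j$ nonzero values, each equal to $\pm1$. Hence
$|\ip{v_i}{v_j}|\le\min(i,j)$, and
\[
\norm y^2\le\sum_{i,j\ge0}\theta^{i+j}\min(i,j)
=\frac{\theta}{(1-\theta)^2}\cdot\frac{\theta}{1-\theta^2}
=\frac1{4\sinh^2(1/2s)}\cdot\frac1{2\sinh(1/s)}\le\frac{s^3}2 .\qedhere
\]
\end{proof}

\begin{remark}
Take $g=f$ and $s=t\ge1$. Then
\[
t(1-e^{-N/t})\le\ip hy+\ip\rho x\le t\,\norm\bw\,(1+1/t)^{1/2},
\]
so $e^{\mu_A(t)}-1\ge(1-e^{-N/t})^2/(t+1)$. Integration over $1\le t\le N$ already gives
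$\norm{\ft A}_1\ge\pi^{-1}\log N-O(1)$. The remaining work recovers the factor $4/\pi$.
\end{remark}

\section{Almost periods}\label{sec:periods}

Call a scale $t$ \emph{light} for $A$ if $t(e^{\mu_A(t)}-1)\le4/3$, that is, if
$\norm\bw^2\le4/3$. The number $4/3$ is chosen to lie between $4/\pi$ and $3/2$.

\begin{proposition}\label{prop:periods}
There are absolute constants $c_1,C_1>0$ with the following property. If $t\ge C_1$ is
light for $A$ and $|A|\ge C_1t$, then $|A\sd(A+d)|\le C_1t$ for at least $c_1t$ integers $d$.
\end{proposition}

\begin{proof}
Let $\eps>0$ be a small absolute constant, to be fixed at the end, and assume
$t\ge1/\eps$. Implied constants in this proof do not depend on $\eps$. Take $h,\rho$ from
Lemma~\ref{lem:szego}. Then $\norm h^2\le2/t$ and $\norm\rho^2\le2t$. Let $B$ consist of
the $M=\lceil512t\rceil$ smallest elements of $A$. Since $h$ is supported in $\N$,
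\begin{equation}\label{eq:causal}
h*f=h*\one_B\quad\text{on }B.
\end{equation}

\smallskip\noindent\emph{Step 1. A structured part of $B$, isolated from the rest.}
Pairing \eqref{eq:predict} with $\one_B$ gives
\[
M\le\norm h\,\norm{\one_B*\tilde\one_B}+\norm\rho M^{1/2}.
\]
The last term is at most $M/2$, so $\norm{\one_B*\tilde\one_B}^2\ge M^2t/8$. Put
\[
m(L)=\max\{|X|:\ X\subset B,\ |X-X|\le Lt\}.
\]
Lemma~\ref{lem:BSG}, with $K=8M/t$, shows that $m(L_0)\ge(Mt/32)^{1/2}\ge4t$ for an
absolute constant $L_0$. The function $m$ is nondecreasing and at most $M$. So there is
$L=3^iL_0$, with $0\le i\le M/(\eps t)$, for which $m(3L)\le m(L)+\eps t$.

Let $X$ attain $m(L)$, and put $Y=B\setminus X$ and $Z=A\setminus X$. For any $k$, each
subset of $X\cup(X+k)$ has a difference set of size at most $3Lt$. Applying this to
$X\cup(Y\cap(X+k))$ yields
\begin{equation}\label{eq:isolated}
|Y\cap(X+k)|\le\eps t\qquad\text{for all }k\in\Z.
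\end{equation}

\smallskip\noindent\emph{Step 2. Candidate periods.}
Let $S$ consist of the $\lceil\eps t\rceil$ largest elements of $X$. Apply
Lemma~\ref{lem:CS} with $\eta=\eps^2$. The resulting set $T\subset S$ has at least
$c(\eps)t$ elements, where $c(\eps)>0$. Fix a positive $d\in T-T$, and write
$\tau g=g(\cdot-d)$ and $\nabla=1-\tau$. By Plancherel's theorem,
\[
\norm{\widehat{\nabla\one_X}}_4^4\le4\norm{\nabla(\one_X*\tilde\one_X)}^2=O(\eps^4t^3).
\]
If $|x|\le1$ and $\norm x_1\le3t$, then
$\norm{\hat x}_4^4\le\norm x_1^2\norm x^2=O(t^3)$. For every such $x$, H\"older's
inequality gives
\begin{equation}\label{eq:uniform}
\norm{\nabla(x*\tilde\one_X)}=\norm{x*\widetilde{\nabla\one_X}}=O(\eps t^{3/2}).
\end{equation}

We also claim that
\begin{equation}\label{eq:overlap}
\big|(X\cup(X+d))\cap(Z\cup(Z+d))\big|\le4\eps t.
\end{equation}
Since $X$ and $Z$ are disjoint, it suffices to count the $b\in X$ with $b-d\in Z$ and
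those with $b+d\in Z$. If $b-d\in Z$, then $b-d\in Y$. If $b+d\in Z$, then either
$b+d\in Y$ or $b+d>\max X$. In the last case $b\in S$, because $d\le\max X-\min S$. Now
\eqref{eq:isolated} gives the claim.

We shall show that $\nabla\one_Z$ has fewer than $8t$ nonzero values. Then
$|A\sd(A+d)|\le2M+8t$ for every positive $d\in T-T$, which proves the proposition.
Suppose instead that it has at least $8t$ nonzero values.

\smallskip\noindent\emph{Step 3. Two tests.}
Let $(x,y)$ be the test pair of $\one_X$ at scale $t$, and put
$\bu=(t^{-3/2}y,\,t^{-1/2}x)$. By \eqref{eq:predict} and \eqref{eq:causal},
\[
\ip{\one_X}x=\ip hy+\ip h{x*\tilde\one_Y}+\ip\rho x .
\]
The function $x*\tilde\one_Y$ is bounded by $\eps t$, by \eqref{eq:isolated}, and its
$\ell^1$ norm is $O(t^2)$. The middle term is therefore $O(\eps^{1/2}t)$. As $|X|\ge4t$,
Lemma~\ref{lem:test} gives
\begin{equation}\label{eq:test1}
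\ip\bw\bu\ge1-e^{-4}-O(\eps^{1/2}),\qquad \norm\bu^2\le1+O(\eps).
\end{equation}

Let $(x',y')$ be the test pair of $\nabla\one_Z$ at scale $2t$, and put
$\bu'=(t^{-3/2}y',\,t^{-1/2}\nabla^*x')$. Pair the equation
$\nabla f=h*\nabla f+\nabla\rho$ with $x'$, using $f=\one_X+\one_Z$. The result is
\[
\ip{\nabla\one_Z}{x'}+\ip{\nabla\one_X}{x'}
=\ip h{y'}+\ip h{x'*\widetilde{\nabla\one_X}}+\ip\rho{\nabla^*x'}.
\]
The two terms involving $X$ are $O(\eps t)$, by \eqref{eq:overlap} and
\eqref{eq:uniform} respectively. Also $\norm{y'}^2\le4t^3$ and
$\norm{\nabla^*x'}^2\le4(t+1)$. Hence
\begin{equation}\label{eq:test2}
\ip\bw{\bu'}\ge2(1-e^{-4})-O(\eps),\qquad \norm{\bu'}^2\le8+O(\eps).
\end{equation}

\smallskip\noindent\emph{Step 4. The tests are almost orthogonal.}
By \eqref{eq:overlap}, $\ip x{\nabla^*x'}=\ip{\nabla x}{x'}=O(\eps t)$. Since $y'$ is
supported in $\N$, we have $\ip y{y'}=\ip\gamma{y'}$, where $\gamma=x*\tilde\one_X$.
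We show that $\gamma$ is almost unchanged by averaging along multiples of $d$, whereas
$y'$ is almost annihilated.

Let $\mathcal M=J^{-1}\sum_{i=0}^{J-1}\tau^i$, with $J=\lceil\eps^{-2/3}\rceil$. By
\eqref{eq:uniform}, $\norm{\gamma-\mathcal M^*\gamma}=O(J\eps t^{3/2})$. Also
$\norm\gamma\le\norm x_1|X|^{1/2}=O(t^{3/2})$.

Let $v_j$ be the functions attached to $\nabla\one_Z$ in Definition~\ref{def:test}. Each
value of $J\mathcal Mv_j$ is a sum of values of $\nabla\one_Z$ at consecutive points of
one residue class modulo $d$. Such a sum telescopes, so $|\mathcal Mv_j|\le1/J$. Since
$\norm{\mathcal Mv_j}_1\le j$, it follows that $\norm{\mathcal Mv_j}\le(j/J)^{1/2}$.
Summing against $e^{-j/(2t)}$ gives $\norm{\mathcal My'}=O(J^{-1/2}t^{3/2})$. Therefore
\[
\ip\gamma{y'}=\ip\gamma{\mathcal My'}+\ip{\gamma-\mathcal M^*\gamma}{y'}
=O(\eps^{1/3}t^3),
\]
and $\ip\bu{\bu'}=O(\eps^{1/3})$.

Together with \eqref{eq:test1} and \eqref{eq:test2}, this implies
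\[
\norm\bw^2\ge\frac{\ip\bw{\bu+\frac14\bu'}^2}{\norm{\bu+\frac14\bu'}^2}
\ge\frac32(1-e^{-4})^2-O(\eps^{1/3})\ge1.44-O(\eps^{1/3}).
\]
If $\eps$ is small enough, this contradicts the lightness of $t$.
\end{proof}

\section{From almost periods to progressions}\label{sec:progressions}

\begin{proposition}\label{prop:structure}
There is an absolute constant $n_0\ge2$ with the following property. If $t\ge n_0$ is
light for $A$, then $|A\sd A'|\le n_0t$ for some union $A'$ of at most $n_0$
progressions, all with the same common difference.
\end{proposition}

\begin{proof}
Put $N=|A|$, $\lambda=C_1t$ and $\Delta(k)=|A\sd(A+k)|$. The function $\Delta$ is even
and subadditive. Fix an integer $j>24C_1/c_1$. We may assume that $N\ge6j\lambda$, since
otherwise $A'=\emptyset$ will serve. By Proposition~\ref{prop:periods}, the symmetric
set $\{k:\Delta(k)\le\lambda\}$ has at least $c_1t$ elements. Write it as
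$\{dk:k\in D\}$, where $d\ge1$ and $\gcd D=1$. Below, $iD$ denotes the $i$-fold sumset.

If $\Delta(k)\le N$ then $|A\cap(A+k)|\ge N/2$, and this happens for at most $2N$ values
of $k$. Hence, with $r=\lfloor N/\lambda\rfloor\ge6j$,
\[ |rD|\le2N\le4r\lambda. \]
Let $\ell=\max D$, and let $\bar D$ be the image of $D$ in $\Z/\ell\Z$. It is symmetric,
contains $0$, and generates the group. For large $t$ we have
$\ell\ge|\bar D|\ge(|D|-1)/2\ge c_1t/3$. Adding $\ell$ to the largest element of $iD$ in
each residue class shows that $|(i+1)D|\ge|iD|+|i\bar D|$. Thus
$|rD|\ge\frac r2|3j\bar D|$, and so
\[ |3j\bar D|\le8\lambda<j|\bar D|. \]

It follows that $3j\bar D=\Z/\ell\Z$. Otherwise there would be points at word distances
$0,3,\dots,3(j-1)$ from $0$, and the translates of $\bar D$ by these points would be $j$
disjoint subsets of $3j\bar D$. Because $0,\pm\ell\in D$, every integer in $[0,\ell]$
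now belongs to $(6j+1)D$. By subadditivity,
\[ \Delta(kd)=O(t)\qquad\text{for }0\le k\le4t. \]

Divide each residue class modulo $d$ into blocks of $m=\lceil t\rceil$ consecutive
terms. Call a pair of integers discordant if exactly one of them is in $A$. The number
of discordant pairs lying in one block, or in two adjacent blocks of a class, is at most
$\sum_{0<k<2m}\Delta(kd)=O(t^2)$.

Let $A'$ be the union of those blocks of which $A$ contains more than half. A block
containing $k$ points of $A\sd A'$ contains at least $km/2$ discordant pairs, so
$|A\sd A'|=O(t)$. Two adjacent blocks, only one of which is in $A'$, give at least
$m^2/4$ discordant pairs. So $A'$ consists of $O(1)$ progressions of difference $d$.
\end{proof}

\section{Digression on unions of few progressions}\label{sec:digression}

Let $A'$ be a union of at most $n$ progressions of difference $d$. Its \emph{jumps} are
the points $b$ at which $\one_{A'}(b)-\one_{A'}(b-d)\ne0$. There are at most $2n$ of
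them, and their signs alternate within each residue class modulo $d$.

\begin{lemma}\label{lem:few}
For each $n$ there exist $c'>0$ and $K\ge n$ with the following property. Suppose that
$2\le v\le\delta(A')/K$, and that no two jumps $b\equiv b'\pmod d$ satisfy
$v/K\le|b-b'|/d\le Kv$. Then
\[
\pi\int_{1/(2v)\le\norm{d\xi}_\T\le1/v}|\ft{A'}|\ \ge\ \Big(\frac4\pi+c'\Big)\log2 .
\]
\end{lemma}

\begin{proof}
Write $R(\xi)=(1-e(d\xi))\ft{A'}(\xi)=\sum_{i=1}^m\sigma_ie(b_i\xi)$, where the $b_i$ are
the jumps and $\sigma_i=\pm1$. Consider the random point $\xi=(j+\eta/v)/d$, where $j$ is
uniform modulo $d$, and $\eta\in[\frac12,1]$ is independent of $j$ with density
$1/(\eta\log2)$. Since $|\ft{A'}|$ is even and $|1-e(d\xi)|\le2\pi\eta/v$, the left side
of the desired inequality is at least $(\log2)\,\E|R(\xi)|$.

If the lemma fails, there is thus a sequence of examples with $K\to\infty$ and
$\limsup\E|R|\le4/\pi$. Implied constants may now depend on this sequence.

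Within each residue class, group the jumps into clusters by joining those at distance
less than $dv/K$. Move all jumps of a cluster to its first point. Their signs add up to
$0$ or $\pm1$. This alters $A'$ in $O(v/K)$ elements and $R(\xi)$ by $O(1/K)$. We may
therefore assume that
\begin{equation}\label{eq:separated}
\delta(A')/v\to\infty,\qquad
|b_i-b_{i'}|\ge Kdv\ \text{ whenever } i\ne i' \text{ and } b_i\equiv b_{i'}\!\!\pmod d.
\end{equation}
In particular $A'$ is not empty. The \emph{span} of a residue class is the distance from
its first jump to its last. Label the jumps so that $b_1<b_2$ are the first and last
jumps of a class of greatest span.

\smallskip\noindent\emph{Passage to the limit.}
Pass to a subsequence along which $m$ and the signs $\sigma_i$ are constant, and each
$\mathbf k\in\Z^m$ has one of two behaviors. Either eventually
$d\nmid\mathbf k\cdot\mathbf b$, or eventually $d\mid\mathbf k\cdot\mathbf b$ and
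$\mathbf k\cdot\mathbf b/(dv)$ converges in $[-\infty,\infty]$. Those $\mathbf k$ of the
second kind for which the limit is finite form a subgroup $\Lambda$. The limit is
additive on $\Lambda$, so it equals $\mathbf k\cdot\beta$ for some $\beta\in\R^m$.

Let $G$ be the compact group dual to $\Z^m/\Lambda$, and let $\chi_i$ be its character
given by the $i$-th basis vector. By the Riemann--Lebesgue lemma,
\[
\E\,e\big((\mathbf k\cdot\mathbf b)\xi\big)\to
\one_\Lambda(\mathbf k)\,\E\,e\big((\mathbf k\cdot\beta)\eta\big)
\qquad\text{for all }\mathbf k\in\Z^m.
\]
So $(e(b_i\xi))_i$ converges in law to $(e(\beta_i\eta)\chi_i)_i$, where the point of $G$
is Haar distributed and independent of $\eta$. Fixing a suitable $\eta$, we obtain
numbers $\omega_i$ of modulus $1$ such that
\begin{equation}\label{eq:limit}
Q=\sum_{i=1}^m\omega_i\chi_i\quad\text{satisfies}\quad\norm Q_{L^1(G)}\le4/\pi.
\end{equation}

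\smallskip\noindent\emph{Analysis of the limit.}
By \eqref{eq:separated}, the $\chi_i$ are distinct and $w=\chi_2/\chi_1$ has infinite
order. Hence $w$ is uniformly distributed on the circle.

Suppose that $\chi_{i'}=\chi_iw^k$ with $i\ne i'$. Then $b_i\equiv b_{i'}\pmod d$ and
$b_{i'}-b_i=k(b_2-b_1)+O(dv)$. By \eqref{eq:separated} and the maximality of $b_2-b_1$,
we must have $k=\pm1$, and $b_i,b_{i'}$ must be the two extreme jumps of their class.
Grouping the terms of $Q$ by cosets of the group generated by $w$ therefore gives
$Q=\sum_{i\in\mathcal I}a_i(w)\chi_i$. Here $a_i$ is either $\omega_i$ or
$\omega_i+\omega_{i'}w$, and $a_1=\omega_1+\omega_2w$.

Characters outside that group have conditional expectation zero given $w$. Thus
\[
\E\big(|Q|\,\big|\,w\big)\ge\big|\E(Q\bar\chi_i\,|\,w)\big|=|a_i(w)|
\qquad\text{for all }i\in\mathcal I.
\]
Since $\E|a_1(w)|=4/\pi$, the bound \eqref{eq:limit} forces
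$\E(|Q|\,|\,w)=|a_1(w)|\ge|a_i(w)|$ almost everywhere. But $a_1$ vanishes at a point of
the circle, and so every $a_i$ vanishes there. Hence no $a_i$ is constant, and
$a_i=\omega_i(1+\omega w)$ with $\omega=\omega_2/\omega_1$. In particular, each residue
class that meets $A'$ has exactly two jumps, at distance $b_2-b_1+O(dv)$.

Now $Q=(1+\omega w)H$, where $H=\sum_{i\in\mathcal I}\omega_i\chi_i$ is a sum over the
first jumps, and $\E(|H|\,|\,w)=1$. So $\norm H_1=1=\int H\,\overline{\omega_i\chi_i}$,
which means that $H\,\overline{\omega_i\chi_i}\ge0$ for each $i\in\mathcal I$. It follows
that $H\cdot\omega_i\chi_i/(\omega_{i'}\chi_{i'})=H$ for all $i,i'\in\mathcal I$.
Therefore $\{\chi_i:i\in\mathcal I\}$ is a coset of a finite subgroup.

This has two consequences far along the sequence. The first jumps lie within $O(dv)$ of
one another, since each $\chi_i/\chi_{i'}$ has finite order. And their residues form a
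coset of a subgroup of $\Z/d\Z$. The integers in $[b_1,b_2)$ having these residues form
a progression, from which $A'$ differs in $O(v)$ elements. This contradicts
\eqref{eq:separated}.
\end{proof}

\section{Proof of the theorem for the integers}\label{sec:proofZ}

The outcome of the preceding sections is that at scales below $\delta(A)$, the set $A$
costs definitely more on average than a progression does.

\begin{proposition}\label{prop:surplus}
There are absolute constants $c_2,C_2>0$ such that
\[
\int_a^b\mu_A(s)\,ds\ \ge\ \Big(\frac4\pi+c_2\Big)\log\frac ba-C_2
\qquad\text{whenever }1\le a\le b\le\delta(A).
\]
\end{proposition}

\begin{proof}
By enlarging $C_2$ we may assume that $a\ge n_0$. Let $t$ be the least light scale in
$[a,b]$, or $t=b$ if there is none. For $a\le s<t$ we have
$\mu_A(s)>\log(1+\frac4{3s})\ge\frac4{3s}-\frac1{s^2}$. Thus
\begin{equation}\label{eq:low}
\int_a^t\mu_A\ge\frac43\log\frac ta-O(1).
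\end{equation}

Let $c',K$ be the constants of Lemma~\ref{lem:few} for $n=n_0$. If $b<2Kt$, then
\eqref{eq:low} suffices. Otherwise $t$ is light, and Proposition~\ref{prop:structure}
provides a set $A'$, which satisfies $\delta(A')\ge b-n_0t\ge b/2$.

Consider the scales $v=2^it$ with $t\le v\le b/(2K)$. There are $\log_2(b/t)-O(1)$ of
them. Since $A'$ has at most $2n_0$ jumps, all but $O(1)$ of these scales satisfy the
hypotheses of Lemma~\ref{lem:few}. The corresponding regions of integration are
essentially disjoint, and lie in $\{1/b\le\norm{d\xi}_\T\le1/t\}$. By
Lemma~\ref{lem:annuli},
\[
\int_t^b\mu_A\ge\Big(\frac4\pi+c'\Big)\log\frac bt-O(1).
\]
Add this to \eqref{eq:low}, and take $c_2=\min(c',\frac43-\frac4\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Let $u=\max(\delta(A),2)$. By Proposition~\ref{prop:surplus},
\begin{equation}\label{eq:below}
\int_0^u\mu_A\ge\Big(\frac4\pi+c_2\Big)\log u-O(1).
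\end{equation}
If $u\ge N/2$, the theorem follows from this and \eqref{eq:superposition}.

Otherwise choose a progression $P$ with $|A\sd P|\le u$. Then $N/2\le|P|\le2N$. Apply
Lemma~\ref{lem:annuli} with $A'=P$. Since $|\sin|$ has mean value $2/\pi$, we obtain
\[
\int_u^N\mu_A\ge2\int_{1/N}^{1/u}\frac{|\sin(\pi|P|\eta)|}{\eta}\,d\eta-O(1)
=\frac4\pi\log\frac Nu-O(1).
\]
Adding \eqref{eq:below} gives $\pi\norm{\ft A}_1\ge\frac4\pi\log N+c_2\log u-O(1)$.
\end{proof}

\section{Proof of the theorem for the line}\label{sec:proofR}

A subset of $\R$ has infinitely many scales below $\delta(E)$. For $p$ near $1$ their
combined surplus outweighs every error term.

\begin{lemma}\label{lem:transfer}
The inequality of Proposition~\ref{prop:surplus} holds for $\mu_E$ whenever
$0<a\le b<\delta(E)/4$.
\end{lemma}

\begin{proof}
By \eqref{eq:lipschitz} and the continuity of $\delta(E)$, we may assume that $E$ is a
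finite union of bounded intervals. Let $A_m=\{k\in\Z:k/m\in E\}$. As $m\to\infty$, the
functions $m^{-1}\ft{A_m}(\xi/m)$ converge pointwise to $\ft E(\xi)$, and they are
$O_E((1+|\xi|)^{-1})$ for $|\xi|\le m/2$. By dominated convergence,
\[ \int_{ma}^{mb}\mu_{A_m}\to\int_a^b\mu_E. \]

It remains to see that $\delta(A_m)\ge mb$ for large $m$. An interval $I'$ of any length
satisfies $|E\sd I'|\ge\delta(E)/2$. So a progression of difference $1$ differs from
$A_m$ in at least $m\delta(E)/2-O_E(1)$ elements. A progression of larger difference
omits at least $m|E|/2-O_E(1)$ elements of $A_m$, and $|E|\ge\delta(E)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:R}]
All three terms scale alike under dilation, so let $|E|=1$. If $\delta(E)=0$, then $E$
is an interval up to a null set, and equality holds. Otherwise put $b=\delta(E)/5$, and
choose an interval $I$ of length $1$ with $|E\sd I|\le10b$. Let
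$\alpha=p-1\in(0,\frac14]$.

We first bound $\mu_I$. For $\theta\in(0,1)$ let
\[
\varphi_\theta(\xi)=\log\Big(1+\frac{\sin^2\pi\theta}{\pi^2t^2\xi^2}\Big),
\qquad\text{so that}\qquad
\mu_I(t)=\int_0^1\sum_{k\in\Z}\varphi_\theta(\theta+k)\,d\theta.
\]
The terms with $k=0,-1$ are each at most $\log(1+t^{-2})$. By monotonicity, the others
add up to at most $\int_\R\varphi_\theta=2t^{-1}\sin\pi\theta$. Hence
\[
\mu_I(t)\le\frac4{\pi t}+2\log(1+t^{-2})=O(1/t),
\]
and by \eqref{eq:scalar},
\begin{equation}\label{eq:Ilow}
\int_0^bt^\alpha\mu_I(t)\,dt\le\frac4\pi\cdot\frac{b^\alpha}\alpha+2\pi b^\alpha.
\end{equation}

On the other hand, Lemma~\ref{lem:transfer} gives
\begin{equation}\label{eq:Elow}
\int_0^bt^\alpha\mu_E(t)\,dt=\int_0^b\alpha a^{\alpha-1}\int_a^b\mu_E(t)\,dt\,da
\ge\Big(\frac4\pi+c_2\Big)\frac{b^\alpha}\alpha-C_2b^\alpha.
\end{equation}
For the larger scales, \eqref{eq:perturb} shows that
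$\mu_E(t)\ge\mu_I(t)-O(b^{1/2}t^{-3/2})$. Since $\alpha\le\frac14$,
\begin{equation}\label{eq:high}
\int_b^\infty t^\alpha\big(\mu_E(t)-\mu_I(t)\big)\,dt\ge-O(b^\alpha).
\end{equation}

Combining \eqref{eq:Ilow}, \eqref{eq:Elow} and \eqref{eq:high} with
\eqref{eq:superposition}, we find that
\[
\kappa_p\big(\norm{\ft E}_p^p-\norm{\ft I}_p^p\big)
\ge b^\alpha\Big(\frac{c_2}\alpha-O(1)\Big).
\]
Here $\kappa_p=O(1)$ and $b^\alpha\ge\frac12\delta(E)^\alpha$. The theorem follows once
$\alpha$ is smaller than a suitable absolute constant.
\end{proof}

\begin{remark}
If $E$ is a union of two intervals, then $\mu_E(t)=O(1/t)$. Use this bound for $t\le b$,
and use \eqref{eq:perturb} with the roles of $E$ and $I$ exchanged for $t\ge b$. The
result is
$\norm{\ft E}_p^p-\norm{\ft{E^\star}}_p^p=O\big(\delta(E)^{p-1}/(p-1)\big)$, which is the
optimality asserted after Theorem~\ref{thm:R}.
\end{remark}

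\end{document}
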